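\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ou}{\overline{u}}
\newcommand{\uu}{\underline{u}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The critical dimension for one-dimensional symmetry\\
in integral equations of convolution type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $u-k*u=f(u)$, with $k$ even, bounded, compactly supported and bounded below near the origin. We prove that monotone solutions joining the wells of a nondegenerate double-well potential are one-dimensional up to dimension~$4$, and that this is false from dimension~$5$ on. For stable solutions, symmetry fails from dimension~$4$ on.
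\end{abstract}

\section*{Introduction}

The subject of this paper is the semilinear equation
\begin{equation}\label{EQ}
\mathcal{L}u=f(u)\quad\text{in }\R^n,\qquad
\mathcal{L}u(x):=\int_{\R^n}\big(u(x)-u(y)\big)\,k(x-y)\,dy .
\end{equation}
The kernel $k$ is measurable and even, has integral one, and satisfies
\begin{equation}\label{KER}
m_0\one_{B_{r_0}}\le k\le M_0\one_{B_{R_0}}
\end{equation}
for some positive $m_0,M_0,r_0,R_0$. We call such kernels \emph{admissible}. They need not be continuous or radial. Equations of this kind describe steady states in models of dispersal and of phase transitions, see e.g.~\cite{AB}.

We ask in which dimensions the monotone solutions of~\eqref{EQ} are \emph{one-dimensional}, that is, functions of $\omega\cdot x$ for some vector $\omega$. The model for this question is due to De Giorgi.

\begin{conj}
If $n\le8$, every bounded solution of $-\Delta u=u-u^3$ in $\R^n$ with $\partial_{x_n}u>0$ is one-dimensional.
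\end{conj}

In the weak form of the conjecture one also assumes that
\begin{equation}\label{LIM}
\lim_{x_n\to\pm\infty}u(x_1,\dots,x_n)=\pm1\quad\text{for every }(x_1,\dots,x_{n-1}).
\end{equation}
The conjecture was proved for $n=2,3$ in~\cite{GG,AC}, and its weak form for $n\le8$ in~\cite{S}. Counterexamples exist for $n\ge9$, see~\cite{DKW}. Recent preprints remove~\eqref{LIM} for $n=4$, see~\cite{CFFFS,LLWWWW}, and for $n\le8$, see~\cite{O}.

For admissible kernels, Hamel and Valdinoci~\cite{HV} proved that monotone solutions, and more generally stable ones, are one-dimensional when $n=2$, for any $f\in C^1$. They asked what happens in higher dimension. The extensions of their theorem in~\cite{HRSV,FS} also concern the plane.

The closest results in higher dimension deal with the \emph{local} anisotropic Allen--Cahn equation. Chen, Lan and Liu~\cite{CLL} proved symmetry in $\R^4$ under~\eqref{LIM}, for $C^{4,\alpha}$ anisotropies. Lu, Wang, Wei and Wu~\cite{LWWW} constructed a stable counterexample in $\R^4$ and a monotone one in $\R^5$, for which~\eqref{LIM} is not asserted. These dimensions come from the anisotropic Bernstein problem, see~\cite{Si,Mo,MY}.

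Here we determine exactly the dimensions in which the weak form of the conjecture holds for~\eqref{EQ}. We take $f\in C^1(\R)$ with
\begin{equation}\label{W}
f=-W',\qquad W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0,\qquad W>0\ \text{ in }(-1,1).
\end{equation}

\begin{thm}\label{POS}
Let $n\le4$, let $k$ be admissible and let $f\in C^1(\R)$ satisfy~\eqref{W}. Let $u$ be a solution of~\eqref{EQ} with $\|u\|_{C^1(\R^n)}<+\infty$ and $\partial_{x_n}u>0$, which satisfies~\eqref{LIM}. Then $u$ is one-dimensional.
\end{thm}

\begin{thm}\label{NEG}
Let $n\ge5$. There are a smooth admissible kernel $k$, a smooth odd $f$ satisfying~\eqref{W}, and a smooth solution $u:\R^n\to(-1,1)$ of~\eqref{EQ} with bounded derivatives, such that $\partial_{x_n}u>0$ and~\eqref{LIM} holds, but $u$ is not one-dimensional.
\end{thm}

Theorem~\ref{STAB}, at the end of the paper, shows that the result of~\cite{HV} on stable solutions fails for every $n\ge4$.

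The proof of Theorem~\ref{POS} follows the outline of Simon's Bernstein theorem~\cite{Si}: a blow-down is either vertical or nowhere vertical. However, it uses no limiting surface energy and no regularity theory for minimal surfaces, and this is why measurable kernels are allowed. Its main tool is a Faber--Krahn inequality for the measure $|\nabla u|^2dx$. We combine it with a stability inequality of Sternberg--Zumbrun type~\cite{SZ} and with a De Giorgi iteration on the tilt, an idea used for minimal hypersurfaces in~\cite{Be}.

In Theorem~\ref{NEG}, the interface is asymptotic to the cylinder over the Clifford cone, as in~\cite{MY}, and the barriers are modelled on those of~\cite{BDG}. The new difficulty is that the anisotropy cannot be prescribed, since it has to be produced by $k$ and $f$. We start from a kernel carried by the cone itself, which is a borderline case, and we gain the required sign from a transition layer with three steps.

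In the proofs we write
$$g(s):=s-f(s),\qquad N(v):=g(v)-k*v,$$
so that~\eqref{EQ} reads $N(u)=0$. Variables on which $u$ does not depend can be added by multiplying $k$ by a smooth admissible kernel in those variables. So it suffices to take $n=4$ in Theorem~\ref{POS} and $n=5$ in Theorem~\ref{NEG}. Standard facts on $BV$ functions are taken from~\cite{AFP}.

\section*{Proof of Theorem~\ref{POS}}

Constants may depend on $k,f,u$, but not on the centres of the balls. Set
$$a:=g'(u),\quad w:=|\nabla u|>0,\quad \nu:=\nabla u/w,\quad \psi:=\partial_4u,\quad Mh:=ah-k*h .$$
Differentiating the equation gives $M\partial_iu=0$. Since $\psi>0$ and $u$ takes all values in $(-1,1)$, we have $g'>0$ in $(-1,1)$. Also $g'(\pm1)>1$, so $c\le a\le C$. Hence $\nabla u=a^{-1}k*\nabla u$ is uniformly continuous, and the translates of $u$ are precompact in $C^1_{\rm loc}$. From $\psi\le Ck*\psi$ and $\psi\ge c^jk^{*j}*\psi$ we get
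\begin{equation}\label{HAR}
\psi(x)\le C_\rho\,\psi(y)\quad\text{if }|x-y|\le\rho .
\end{equation}
We fix $b\in(0,1)$ with $g'(s)\ge1+c$ for $b\le|s|\le1$, and we let $\cC:=\{|u|\le b\}$.

\medskip\noindent\textbf{Minimality and blow-downs.}
Let $E_v(x):=\frac14\int(v(x)-v(y))^2k(x-y)\,dy+W(v(x))$. Let $U^t$, $t\in\R$, be a $C^1$ family of solutions with $0<\partial_tU^t\le C$ and $U^t\to\pm1$ pointwise as $t\to\pm\infty$. If $|v|\le1$ and $v=U^0$ outside a bounded set, then
\begin{equation}\label{WEI}
\int(E_v-E_{U^0})=\int G_v,\qquad
G_v:=\int_\R\one_{\{U^t<v\}}\,\partial_tU^t\;k*(U^t-v)_+\,dt\ \ge0 .
\end{equation}
This is a Weierstrass formula, in the spirit of~\cite{AAC,CEF}. To prove it, put $v_t:=\min\{v,U^t\}$. The Lipschitz function $t\mapsto\int(E_{v_t}-E_{U^{\min\{t,0\}}})$ tends to $0$ at $-\infty$ and to the left side of~\eqref{WEI} at $+\infty$. Its derivative is $\int\partial_tv_t\,N(v_t)$, and $N(v_t)=k*(U^t-v)_+$ where $U^t<v$.

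Taking $U^t=u(\cdot+te_4)$, we see that $u$ minimizes the energy among its compactly supported perturbations with values in $[-1,1]$. Now let $|v|\le1$ be arbitrary. Let $v'$ equal $u$ in $B_\rho$ and $v$ outside, and let $v'':=u+v-v'$. Then
$$\int(E_{v'}-E_v)+\int(E_{v''}-E_u)=\int_{B_\rho}\int_{\R^4\setminus B_\rho}(u-v)(x)\,(u-v)(y)\,k(x-y)\,dy\,dx .$$
The second term is nonnegative. Averaging in $\rho$, for each $R\ge1$ we find $\rho\in[R,2R]$ with
\begin{equation}\label{EXC}
\int(E_{v'}-E_v)\le\frac CR\int_{B_{2R}}|u-v| .
\end{equation}
With $v=\pm1$, this gives
\begin{equation}\label{EN}
|\cC\cap B_R|\le C\int_{B_R}W(u)\le\frac CR\min_\pm\int_{B_{2R}}|u\mp1|\le CR^3 .
\end{equation}
Let $h=w$, or $h=w-\partial_eu$ with $|e|=1$. Then $h\ge0$ and $Mh\le0$. Testing with a cut-off $\eta$ at scale $R$, for which $|k*\eta-\eta|\le CR^{-2}$, we get
\begin{equation}\label{TAIL}
\int_{B_R}h\le C\int_{\cC\cap B_{2R}}h+CR^2,\qquad\text{and in particular}\qquad\int_{B_R}w\le CR^3 .
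\end{equation}

Given any points $x_j$ and radii $R_j\to\infty$, put $v_j:=u(x_j+R_j\,\cdot)$ and $\nu_j:=\nabla v_j/|\nabla v_j|$. By~\eqref{EN} and~\eqref{TAIL}, a subsequence converges in $L^1_{\rm loc}$ to some $\chi\in BV_{\rm loc}(\R^4;\{\pm1\})$ with $|D\chi|(B_\rho)\le C\rho^3$. We call $\cB$ the set of all these limits, and we write $D\chi=\nu_\chi|D\chi|$.

\begin{lem}\label{STRICT}
Let $v_j\to\chi$, and let $\Theta\in C^1$ be nondecreasing with $\Theta(\pm1)=\pm1$. Then
$$\int\Xi(x,\nu_j)\,|\nabla\Theta(v_j)|\,dx\to\int\Xi(x,\nu_\chi)\,d|D\chi|\qquad\text{for all }\Xi\in C_c(\R^4\times S^3).$$
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{TILT}
\text{if }\chi=\sgn(e\cdot x)\text{ with }|e|=1,\text{ then }|\nabla v_j|-\partial_ev_j\to0\text{ in }L^1_{\rm loc}.
\end{equation}
By~\cite{AB}, the one-dimensional energy in the direction $e$ has a nondecreasing minimizer $U$ among the functions $\R\to[-1,1]$ with limits $\pm1$ at $\pm\infty$. The function $U(e\cdot x)$ solves~\eqref{EQ}. Since $g'>0$ in $[-1,1]$, it follows that $U\in C^1$ and $0<U'\le C$. We use~\eqref{WEI} with $U^t=U(e\cdot(x-x_j)+t)$, and~\eqref{EXC} with $v=U^0$. This gives
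$$\int_{B_{\rho R_j}(x_j)}G_u=o(R_j^3)\quad\text{for every }\rho .$$

For each $\delta>0$ there is $L$ such that
$$x\in\cC\ \text{ and }\int_{B_L(x)}G_u<\frac1L\quad\Longrightarrow\quad w(x)-\partial_eu(x)<\delta .$$
Otherwise, some limit $\tilde u$ of translates of $u$ would satisfy $G_{\tilde u}=0$ a.e., $|\tilde u(0)|\le b$ and $|\nabla\tilde u(0)|>\partial_e\tilde u(0)$. Write $\tilde u(x)=U(e\cdot x+\tau(x))$, with $\tau:\R^4\to[-\infty,\infty]$ continuous. The vanishing of $G_{\tilde u}$ forces $\tau(y)\ge\tau(x)$ whenever $|x-y|<r_0$. So $\tau$ is constant, a contradiction. Claim~\eqref{TILT} now follows from~\eqref{EN} and~\eqref{TAIL}.

In general, let $\mu$ be a weak limit of the measures $|\nabla\Theta(v_j)|\,dx$. By~\eqref{EN}, \eqref{TAIL} and the Poincar\'e inequality, $\mu(B_r(x))\le C|D\chi|(B_{4r}(x))$ for all balls. Hence $\mu\le C|D\chi|$. At a point $x$ of the reduced boundary with normal $e$, \eqref{TILT} and a diagonal argument give $(\mu-e\cdot D\chi)(B_r(x))=o(r^3)$ as $r\to0$. Thus $\mu=|D\chi|$, and Reshetnyak's continuity theorem concludes the proof.
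\end{proof}

By diagonal arguments, $\cB$ is closed under translations, dilations and $L^1_{\rm loc}$ limits, and
\begin{equation}\label{CLO}
\chi_j\to\chi\text{ in }\cB\quad\Longrightarrow\quad|D\chi_j|\rightharpoonup|D\chi| .
\end{equation}

\medskip\noindent\textbf{A Faber--Krahn inequality.}
A \emph{test function} will be a bounded measurable function with compact support. Let $dm:=w^2dx$ and $Q(h):=\int hMh$. For scalar or vector $\varphi$, let
$$D(\varphi;\Omega):=\iint_{\Omega\times\Omega}|\varphi(x)-\varphi(y)|^2\,w(x)w(y)\,k(x-y)\,dx\,dy,\qquad D(\varphi):=D(\varphi;\R^4).$$
For $h$ locally bounded and $\varphi$ a test function, symmetrization gives
\begin{equation}\label{GS}
Q(h\varphi)=\int\varphi^2hMh+\frac12\iint(\varphi(x)-\varphi(y))^2\,h(x)h(y)\,k(x-y)\,dx\,dy .
\end{equation}
The choice $h=\psi$ shows that $Q\ge0$. Next,
$$q(x):=-Mw(x)=\frac12\int|\nu(x)-\nu(y)|^2w(y)\,k(x-y)\,dy\ge0,$$
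and the choice $h=w$ gives
\begin{equation}\label{SZ}
0\le Q(w\varphi)=\tfrac12D(\varphi)-\int qw\varphi^2 .
\end{equation}
In particular $D(\varphi\nu)\le D(\varphi)+2\int qw\varphi^2\le2D(\varphi)$. Finally, we compute $\sum_iQ(\varphi\,\partial_iu)$ once with $h=\psi$ and once with $h=\partial_iu$. For $Y:=\varphi\nabla u/\psi$, we obtain
\begin{equation}\label{YY}
\iint|Y(x)-Y(y)|^2\,\psi(x)\psi(y)\,k(x-y)\,dx\,dy\le D(\varphi).
\end{equation}

By~\eqref{EN}, no limit of translates of $u$ is a constant in $[-b,b]$. So we can fix $\rho_0\ge2r_0$ with $m(B_{\rho_0}(x))\ge c$ for all $x\in\cC$.

\begin{lem}\label{REG}
For each $\delta\in(0,\frac18]$ there are $c_\delta,C_\delta>0$ with the following property. Call $x\in\cC$ \emph{regular} if $w\ge c_\delta$ and $|\nu-\nu(x)|\le\delta$ in $B_{\rho_0}(x)$. Let $\cN$ be the set of the other points of $\cC$, and $\cN^+$ its $\rho_0/2$-neighbourhood. Then
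$$\int_{\cN^+}\varphi^2dm\le C_\delta D(\varphi)\quad\text{for all test functions }\varphi\ge0 .$$
Moreover, for $R\ge1$, the set $\cN\cap B_R$ is covered by at most $C_\delta R$ balls of radius $\rho_0$.
\end{lem}

\begin{proof}
We claim that, for some integer $j$ and $c_\delta=1/j$, every $x\in\cN$ and every $\varphi\ge0$ satisfy
$$\int_{B_{\rho_0}(x)}\varphi^2dm\le j\iint_{B_j(x)\times B_j(x)}|Y(y)-Y(z)|^2\psi(y)\psi(z)\,k(y-z)\,dy\,dz .$$
If not, take counterexamples $x_j,\varphi_j$. Translate $x_j$ to the origin, and normalize both $\psi(x_j)$ and the left side to $1$. By~\eqref{HAR} and~\eqref{KER}, a subsequence of $Y_j$ converges in $L^2_{\rm loc}$ to a nonzero constant vector, of direction $e$ say. So the translates of $\nu$ converge to $e$ locally in measure, and a limit $\tilde u$ of the translates of $u$ satisfies $\nabla\tilde u=|\nabla\tilde u|e\not\equiv0$. The linearized equation gives $|\nabla\tilde u|>0$ everywhere. Hence $x_j$ is regular for large $j$, a contradiction.

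We sum the claim over a maximal $\rho_0/2$-separated subset of $\cN$ and use~\eqref{YY}. This proves the inequality. For the covering statement, take as $\varphi$ a cut-off at scale $R+\rho_0$, for which $D(\varphi)\le CR$ by~\eqref{TAIL}.
\end{proof}

Let $\bar\varphi$ be the convolution of $\varphi$ with a fixed nonnegative mollifier supported in $B_{r_0/2}$. Since $w\ge c_\delta$ near regular points, \eqref{KER} gives
\begin{equation}\label{MO2}
\int_{(\cC\setminus\cN)\cap B_R}\big(|\nabla\bar\varphi|^2+|\varphi-\bar\varphi|^2\big)\le C_\delta D(\varphi;B_{2R})\qquad\text{for }R\ge1+r_0 .
\end{equation}
If also $|\varphi|\le1$, then~\eqref{EN} and Lemma~\ref{REG} yield
\begin{equation}\label{MO1}
\int_{\cC\cap B_R}\big(|\nabla\bar\varphi|+|\varphi-\bar\varphi|\big)\le C_\delta\big(R^3D(\varphi;B_{2R})\big)^{1/2}+C_\delta R .
\end{equation}

\begin{lem}\label{FK}
Every test function $\varphi\ge0$ satisfies
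$$\int\varphi^2dm\le C\big(1+m(\{\varphi>0\})\big)^{2/3}D(\varphi).$$
\end{lem}

\begin{proof}
Take $\delta=\frac18$ and consider the Lipschitz vector field
$$X:=\min\{1,\,4\operatorname{dist}(\cdot,\cN)/\rho_0\}\;\overline{\varphi\nu}.$$
Since $Q(h)\ge\int(a-1)h^2$, \eqref{SZ} gives $\int\varphi^2dm\le C\int_\cC\varphi^2dm+CD(\varphi)$. Together with Lemma~\ref{REG} and~\eqref{MO2}, applied to $\varphi\nu$, this shows that
\begin{equation}\label{XX}
\int\varphi^2dm\le C\int_\cC|X|^2w+CD(\varphi),\qquad\int_\cC|\nabla X|^2w\le CD(\varphi).
\end{equation}

Let $\Sigma=\{u=t\}$ with $|t|\le b$; this is a $C^1$ hypersurface. At the points of $\Sigma$ where $X\ne0$, the direction of $X$ is within $\frac18$ of $\nu$. Consider one of the eight functions $Z=(\pm X_i-|X|/4)_+$ on $\Sigma$. On its support we have $|\nu_i|\ge\frac18$, so the projection of $\Sigma$ along $e_i$ is a local diffeomorphism there. Define $z$ on $\R^3$ by letting $z^2$ be the sum of $Z^2$ over each fibre. Then $z$ is Lipschitz with compact support, and $|\nabla z|^2$ is at most $C$ times the sum of $|\nabla_\Sigma Z|^2$ over the fibre. The Sobolev inequality in $\R^3$ gives
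$$\int_\Sigma Z^6\le8\int_{\R^3}z^6\le C\Big(\int_\Sigma|\nabla_\Sigma X|^2\Big)^3 .$$
The sum of the eight functions $Z$ is at least $|X|/4$. Hence, by interpolation,
$$\int_\Sigma|X|^2\le C\Big(\int_\Sigma|\nabla_\Sigma X|^2\Big)^{3/5}\Big(\int_\Sigma|X|\Big)^{4/5}.$$
Near a regular point, $\Sigma$ is a graph with bounded slope and $w\ge c$. So $\int_\Sigma|X|\le C\int\varphi\,dm$, uniformly in $t$. Integrating in $t$ and using~\eqref{XX}, we get
$$\int\varphi^2dm\le CD(\varphi)+CD(\varphi)^{3/5}\Big(\int\varphi\,dm\Big)^{4/5}.$$
The lemma follows, since $(\int\varphi\,dm)^2\le m(\{\varphi>0\})\int\varphi^2dm$.
\end{proof}

\begin{lem}\label{DG}
For each $\Lambda\ge0$ there is $\e_\Lambda>0$ with the following property. Let $|e|=1$ and $t>0$, and suppose that $\nu\cdot e\ge-\Lambda t$ in $\R^4$. If
$$\liminf_{R\to\infty}R^{-3}\,m\big(B_R(0)\cap\{\nu\cdot e<t\}\big)<\e_\Lambda,$$
then $\nu\cdot e\ge t/2$ in $\R^4$.
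\end{lem}

\begin{proof}
For $\tau\in[t/2,t]$ let $s:=(\tau-\nu\cdot e)_+\le(1+2\Lambda)\tau$ and $\xi:=ws=(\tau w-\partial_eu)_+$. Where $\xi>0$ we have $M\xi\le-\tau q$. For a Lipschitz cut-off $\eta$, \eqref{GS} therefore gives
$$Q(\xi\eta)+\tau\int q\xi\eta^2\le C\|\nabla\eta\|_\infty^2\int_{\operatorname{supp}\eta+B_{R_0}}s^2dm .$$
Both terms on the left are nonnegative, and $\frac12D(s\eta)=Q(\xi\eta)+\int q\xi s\eta^2$ by~\eqref{SZ}. Thus
\begin{equation}\label{CAC}
D(s\eta)\le C_\Lambda\|\nabla\eta\|_\infty^2\int_{\operatorname{supp}\eta+B_{R_0}}s^2dm .
\end{equation}
Let $\theta_i:=(1+2^{-i})/2$ and $A_i:=R^{-3}m(B_{\theta_iR}(0)\cap\{\nu\cdot e<\theta_it\})$. As long as $A_i\ge R^{-3}$ and $2^{-i-3}R\ge R_0$, Lemma~\ref{FK} and~\eqref{CAC} give
$$A_{i+1}\le C_\Lambda16^iA_i^{5/3}.$$
If $A_0<\e_\Lambda$ and $\e_\Lambda$ is small, induction gives $A_i\le64^{-i}A_0$ for these indices. Then $A_i\ge R^{-3}$ forces $2^i\le\sqrt R$, so for large $R$ the iteration continues until $A_i<R^{-3}$. Letting $R\to\infty$ along a sequence, we obtain $m(\{\nu\cdot e<t/2\})\le1$. Lemma~\ref{FK} and~\eqref{CAC}, with $\tau=t/2$, now give $\int_{B_R}s^2dm\le CR^{-2}$ for all $R$. Hence $s\equiv0$.
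\end{proof}

\medskip\noindent\textbf{Flatness of the blow-downs.}

\begin{lem}\label{CYL}
If $\chi\in\cB$ is invariant in some direction $e$, then $\chi$ is constant or has the form $\sgn(\omega\cdot x-c)$.
\end{lem}

\begin{proof}
We first arrange that the sequence defining $\chi$ satisfies
\begin{equation}\label{SMALL}
D(\nu;B_{\rho R_j}(x_j))=o(R_j)\quad\text{for every }\rho .
\end{equation}
Fix $\rho$ and take $L$ large. Let $\eta_0$ be the product of a logarithmic cut-off in the distance from $\R e$, between $\rho$ and $\sqrt L$, and a linear cut-off in $|x\cdot e|$, between $L$ and $2L$. By~\eqref{TAIL}, the integral of $|\nabla v_j|$ over a tube of radius $r\in[\rho,L]$ and length $4L$ is at most $Cr^2L$. Hence
$$D\big(\eta_0((\cdot-x_j)/R_j)\big)\le CR_jL/\log L .$$
By~\eqref{SZ}, on one of about $L/\rho$ disjoint balls of radius $\rho R_j$ centred on $x_j+\R e$, the integral of $qw$ is at most $C\rho R_j/\log L$. Moving $x_j$ to its centre does not change the limit $\chi$. A diagonal argument gives~\eqref{SMALL}.

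We claim that there are no points $p_1,p_2$ of the reduced boundary with linearly independent normals $\omega_1,\omega_2$ and $(p_2-p_1)\cdot\omega_1\ne0$. Suppose that there are. Choose a $2$-dimensional subspace $\Pi\ni p_2-p_1$ on which $\omega_1,\omega_2$ have independent projections. The two lines $\{x\in p_1+\Pi:(x-p_i)\cdot\omega_i=0\}$ cross. Let $B_{\rho/2}$ contain $p_1$, $p_2$ and the crossing point, and fix a small $\delta$. For $y\in\Pi^\perp$ with $|y|<r$, and $|t|<b$, let
$$\Gamma_j(y,t):=\{v_j=t\}\cap(p_1+y+\Pi)\cap B_\rho .$$
If $r$ is small and then $j$ is large, most pairs $(y,t)$ have the following two properties.

(a) \emph{For $i=1,2$, the set $\Gamma_j(y,t)$ has a point in $B_{Cr}(p_i)$ at which $|\nu_j-\omega_i|\le\delta$.} To see this, consider the segments parallel to the projection of $\omega_i$ on $\Pi$ that cross the tangent hyperplane at $p_i$ in a box of size $Cr$. By the $L^1$ convergence, on most of them $v_j$ takes all values in $(-b,b)$. By the one-dimensional area formula, the pairs (segment, $t$) for which $t$ is attained at a point with $|\nu_j-\omega_i|>\delta$ have measure at most $\int_{B_{Cr}(p_i)\cap\{|\nu_j-\omega_i|>\delta\}}|\nabla v_j|$. By Lemma~\ref{STRICT}, the upper limit of this integral is $o(r^3)$.

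(b) \emph{All points of $\Gamma_j(y,t)$ are regular, and $\int_{\Gamma_j(y,t)}|\nabla\bar\nu_j|\,d\mathcal H^1\le\delta$.} Here regular points and $\bar\nu$ are rescaled like $u$. Indeed, the rescaled set $\cN$ is covered in $B_\rho$ by $O(R_j)$ balls of radius $\rho_0/R_j$, so its projection on $\Pi^\perp$ has area $O(1/R_j)$. Moreover, $\int_{B_\rho\cap\{|v_j|\le b\}}|\nabla\bar\nu_j|\,|\nabla v_j|\to0$ by~\eqref{MO1} and~\eqref{SMALL}, and we apply the coarea formula in each slice.

Fix such a pair, and recall that $|\nu_j-\bar\nu_j|\le\delta$ at regular points. By the implicit function theorem, the point in (a) lies on a $C^1$ arc of $\Gamma_j(y,t)$. By (b), we have $|\nu_j-\omega_i|\le4\delta$ along this arc, so it continues in both directions up to $\partial B_\rho$. For small $\delta$ and $r$ the two arcs are close to the two lines, and so they meet. This gives $|\omega_1-\omega_2|\le8\delta$, a contradiction.

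Now fix a point $p_1$ of the reduced boundary, if there is one. By the claim, $\nu_\chi=\pm\omega_1$ outside the tangent hyperplane at $p_1$. The same holds $|D\chi|$-a.e.\ on this hyperplane, by the locality of tangent planes. So $\chi$ is a function of $\omega_1\cdot x$. It has finitely many jumps, since $|D\chi|(B_\rho)\le C\rho^3$. Applying~\eqref{CLO} to $\chi(R\,\cdot)$ as $R\to\infty$, we see that it has at most one.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{POS}]
The function $e\mapsto\inf_{\R^4}\nu\cdot e$ is continuous on $S^3$, nonnegative at $e_4$ and negative at $-e_4$. Fix $e$ at which it vanishes. Let $\chi$ be a limit of $u(R_j\,\cdot)$, and set
$$\mu:=\one_{\{\nu_\chi\cdot e=0\}}D\chi .$$
If $\mu=0$, then Lemma~\ref{STRICT} shows that Lemma~\ref{DG} applies with $\Lambda=0$ and some small $t$. This contradicts the choice of $e$. Thus $\mu\ne0$.

Next we show that $\mu$ is curl-free. For $\delta>0$, the function $h:=\nu\cdot e+\delta$ satisfies
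$$\int(h(x)-h(y))\,w(y)\,k(x-y)\,dy=q(x)(h(x)-\delta)\ge0 .$$
We multiply by $w\eta^2/h$, with $\eta$ a cut-off equal to $1$ in $B_R$, and we use the identity
$$(h(x)-h(y))\Big(\frac{\eta^2(x)}{h(x)}-\frac{\eta^2(y)}{h(y)}\Big)=(\eta(x)-\eta(y))^2-h(x)h(y)\Big(\frac{\eta(x)}{h(x)}-\frac{\eta(y)}{h(y)}\Big)^2 .$$
Since $(s-s')^2/(ss')\ge(\log s-\log s')^2$, we get $D(\log h;B_R)\le D(\eta)\le CR$. So the function
$$\varphi_\delta(\nu):=1-\frac{\log(1+(\nu\cdot e)_+/\delta)}{\log(1+1/\delta)}\in[0,1]$$
satisfies $D(\varphi_\delta(\nu);B_R)\le CR/\log^2(1+1/\delta)$. Take $\Theta$ in Lemma~\ref{STRICT} with $\Theta'$ supported in $[-b,b]$, and let $\zeta\in C_c^\infty(\R^4)$. In $\int\varphi_\delta(\nu_j)\,\nabla\Theta(v_j)\wedge\nabla\zeta$, we replace $\varphi_\delta(\nu_j)$ by its mollification and integrate by parts. Estimate~\eqref{MO1}, used with the parameter $\frac18$, gives in the limit
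$$\Big|\int\varphi_\delta(\nu_\chi)\;\nu_\chi\wedge\nabla\zeta\;d|D\chi|\Big|\le\frac{C_\zeta}{\log(1+1/\delta)} .$$
Letting $\delta\to0$, we find that $\mu$ is curl-free. Since $\mu\cdot e=0$, it follows that $\partial_e\mu=0$.

The function $\chi$ is nondecreasing in the direction $e$. So $\chi(\cdot+te)$ converges, as $t\to\pm\infty$, to functions $\chi^\pm\in\cB$ which are invariant in this direction, with $\chi^-\le\chi\le\chi^+$. By~\eqref{CLO}, $|D\chi^\pm|\ge|\mu|\ne0$. By Lemma~\ref{CYL}, the sets $\{\chi^\pm=1\}$ are nested half-spaces whose boundaries meet. Hence they coincide, and $\chi=\sgn(\omega\cdot x-c)$ with $|\omega|=1$.

Finally, let $e'$ be any unit vector with $e'\cdot\omega>0$. By Lemma~\ref{STRICT}, we can apply Lemma~\ref{DG} to $e'$, with $t=e'\cdot\omega/2$ and $\Lambda=1/t$. So $\nu\cdot e'>0$ for all such $e'$, which means that $\nu\equiv\omega$.
\end{proof}

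\section*{Proof of Theorem~\ref{NEG}}

We write points of $\R^5$ as $(x,t)$, with $x=(x',x'')\in\R^2\times\R^2$, and we set $r:=|x|$ and $x^\star:=(x'',x')$. A function is \emph{invariant} if it depends on $x$ only through $|x'|$ and $|x''|$. It is \emph{symmetric} if, in addition, it is unchanged by $x\mapsto x^\star$.

\medskip\noindent\textbf{The kernel.}
For a finite measure $\mu$ with compact support in $\R^4$ and for $\varpi>0$, consider the convex, $1$-homogeneous functions
$$\sigma_\mu(p):=\int|p\cdot z|\,d\mu(z),\qquad\sigma_{\mu,\varpi}(p):=\min_{\ell\ge0}\Big\{\varpi\ell+\int(|p\cdot z|-\ell)_+\,d\mu(z)\Big\}.$$
We denote by $j_p$ the density of $p\cdot z$ under $k(z)\,dz$.

\begin{lem}\label{KERNEL}
There are a smooth symmetric admissible kernel $k$ on $\R^4$, numbers $\varpi,\alpha\in(0,1)$ and an invariant $F\in C^\infty(\R^4\setminus\{0\})$ with the following properties.

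\emph{(i)} For $p\ne0$ there is $\ell=\ell(p)>0$ with $\int_{|s|>\ell}j_p=\varpi$, $j_p(\ell)>0$ and $j_p=0$ in $[2\ell,\infty)$.

\emph{(ii)} $F$ is homogeneous of degree $1+\alpha$, it has the sign of $|x'|-|x''|$, $F(x^\star)=-F(x)$ and $\nabla F\ne0$.

\emph{(iii)} The function $\sigma:=\sigma_k+\frac43\sigma_{k,\varpi}$, which is smooth off the origin by \emph{(i)}, satisfies
$$F\,\dv\big(\nabla\sigma(\nabla F)\big)\ge cF^2\quad\text{on }\{r=1\}.$$
\end{lem}

\begin{proof}
\emph{Step 1: a differential inequality.} A symmetric $1$-homogeneous function $\sigma$ is determined by its \emph{profile} $S(\theta)$, which is its value at $|p'|=1+\theta$, $|p''|=|1-\theta|$. The profile is even, and $S(1)=2S'(1)$ if $\sigma$ is differentiable. Write $|x'|=\varrho(1+\tau)$ and $|x''|=\varrho(1-\tau)$.

Let $\tau(\theta)$ be an odd increasing diffeomorphism of $[-1,1]$, with inverse $\theta(\tau)$ and with $\alpha:=1/\tau'(0)<1$. Define
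$$F:=\varrho^{1+\alpha}\,\Xi(\tau),\qquad\frac{\Xi'}{\Xi}=\frac{1+\alpha}{\tau+\theta(\tau)},\qquad\Xi'(0)=1 .$$
Then $\Xi$ is smooth and odd, and the derivatives of $F$ in $|x'|$ and $|x''|$ are a positive multiple of $(1+\theta,-(1-\theta))$. We shall take $\frac{1-\theta}{1+\theta}=\kappa_0\frac{1-\tau}{1+\tau}$ near $\theta=1$, with $\kappa_0$ constant. Then $F$ is a multiple of a power of $|x'|^2-\kappa_0|x''|^2$ near $\{x''=0\}$, and (ii) holds.

The derivatives of $\sigma$ in $|p'|$ and $|p''|$ are $\frac12(S+(1-\theta)S')$ and $\frac12(S-(1+\theta)S')$. Taking the divergence, we find
$$2\varrho\,(1-\tau^2)\,\tau'\,\dv\big(\nabla\sigma(\nabla F)\big)=G[S,\tau]:=2\tau'\big(S'-\tau(S-\theta S')\big)-(1-\tau^2)(\theta+\tau)S'' .$$
Note that $G$ is linear in $S$ and vanishes at $\theta=1$. For (iii) it suffices to obtain
\begin{equation}\label{GOAL}
G[S,\tau]\ge c\,\theta(1-\theta)\quad\text{in }(0,1).
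\end{equation}

\emph{Step 2: a borderline measure.} Let $\mu$ be uniform on a torus $\{|z'|=|z''|=\text{const}\}$. Using the half-sum and the half-difference of the two angles, we see that the profile of $\sigma_\mu$ is a multiple of the complete elliptic integral
$$S_0(\theta):=\int_0^{\pi/2}\sqrt{\cos^2\phi+\theta^2\sin^2\phi}\;d\phi .$$
This function is $C^1$. For $\theta\ne0$ it is smooth, with $S_0''>0$, and $S_0''=\log(1/|\theta|)+O(1)$ near $0$. It satisfies Legendre's equation
$$m_*:=\theta(1-\theta^2)S_0''=(1+\theta^2)S_0'-\theta S_0,$$
which says that $G[S_0,\theta]=0$. Let $S_1$ be a smooth profile. Using $m_*'=(1+\theta^2)S_0''-S_0+\theta S_0'$, we compute
\begin{equation}\label{LIN}
\frac{d}{d\e}\Big|_{\e=0}G[S_0+\e S_1,\theta+\e y]=2\theta^{3/2}\big((\theta^{-3/2}m_*y)'+h_1\big),
\end{equation}
where $h_1:=\theta^{-3/2}\big((1+\theta^2)S_1'-\theta S_1-\theta(1-\theta^2)S_1''\big)=O\big(\theta^{-1/2}(1-\theta)\big)$. Integration by parts gives
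$$\int_0^1h_1=I(S_1),\qquad I(S):=\frac34\int_0^1\big(S(\theta)-S(0)\big)\frac{1-\theta^2}{\theta^{5/2}}\,d\theta-2S(0).$$
For the profile of a convex function, the integrand in $I$ is nonnegative.

\emph{Step 3: a perturbation with $I>0$.} Let $\mu_1$ be the sum of the uniform probability measures on the unit circles of $\R^2\times\{0\}$ and $\{0\}\times\R^2$. The profile of $\sigma_{\mu_1}$ is the constant $4/\pi$, for which $I=-8/\pi$.

For $A$ and $\ell$ close to $1$, the mean of $(A|\cos\phi|-\ell)_+$ is $(c_*+o(1))(A-\ell)_+^{3/2}$, with $c_*:=4\sqrt2/(3\pi)$. Let $S^*$ be the profile of $\sigma_{\mu_1,\varpi_1}$, with $\varpi_1:=3c_*h$. Writing $\ell=1-h^2s$, we get, as $h\to0$,
$$S^*(h^2\vartheta)=\varpi_1+c_*h^3\big(n_*(\vartheta)+o(1)\big),\qquad n_*(\vartheta):=\min_{s\in\R}\big\{(s+\vartheta)_+^{3/2}+(s-\vartheta)_+^{3/2}-3s\big\}.$$
At the minimum, $(s+\vartheta)_+^{1/2}+(s-\vartheta)_+^{1/2}=2$. Hence $n_*'(\vartheta)=\frac32\min\{\vartheta,2\}$ for $\vartheta\ge0$, and
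$$\int_0^\infty(n_*(\vartheta)-n_*(0))\,\vartheta^{-5/2}d\vartheta=4\sqrt2 .$$
By Fatou's lemma, $\liminf_{h\to0}I(S^*)\ge3\sqrt2\,c_*=8/\pi$. Because $\frac43>1$, we can fix $h$ so small that the profile of $\sigma_{\mu_1}+\frac43\sigma_{\mu_1,\varpi_1}$ has $I>0$.

We now replace $\mu_1$ by a smooth symmetric density $k_1$ of the same mass, positive exactly in a thin neighbourhood of the two circles. The optimal $\ell$ is close to $\max\{|p'|,|p''|\}$, so (i) holds for $k_1$ and $\varpi_1$, with $\ell>|p|/2$. The profile $S_1$ of $\sigma_{k_1}+\frac43\sigma_{k_1,\varpi_1}$ is smooth, and $I(S_1)>0$ by Fatou's lemma again.

\emph{Step 4: the choice of $\tau$.} We look for
$$\tau=\frac{\theta+\e Y}{1+\e\theta Y},$$
with $Y$ smooth and odd, $Y=\theta$ near $0$, and $Y$ a large negative constant near $1$. This has the form required in Step~1, with $\tau'(0)=1+\e$. In~\eqref{LIN} it corresponds to $y=(1-\theta^2)Y$.

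With these values of $Y$, the function $\theta^{-3/2}m_*y+\int_0^\theta h_1$ tends to $0$ at $\theta=0$ and to $I(S_1)>0$ at $\theta=1$. Its derivative is at least $c\,\theta^{-1/2}\log(1/\theta)$ near $0$, and at least $c(1-\theta)$ near $1$. Since $m_*>0$ in $(0,1)$, we can extend $Y$ from small neighbourhoods of the endpoints so that this derivative is positive throughout.

Then~\eqref{LIN} is at least $c\,\theta(1-\theta)\log(2/\theta)$. The second derivative in $\e$ of $G[S_0+\e S_1,\tau]$ is bounded by a multiple of the same function. So we can fix $\e>0$ such that~\eqref{GOAL} holds for $S=S_0+\e S_1$.

\emph{Step 5: smoothing the torus.} Write $\theta=\tanh s$ and $S=\hat S(s)/\cosh s$, so that $S''=\cosh^3s\,(\hat S''-\hat S)$. Multiplying the radii of the torus by $e^{\pm\xi}$ translates $\hat S$ by $\xi$. We average in $\xi$ with an even mollifier of width $\delta$, nonincreasing on $(0,\infty)$, and we also average over dilations. This gives a smooth symmetric density $k_0$ supported in $B_{1/2}$. With a suitable normalization, the profile of $\sigma_{k_0}$ converges smoothly to $S_0$ away from $\theta=0$ as $\delta\to0$.

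Let $S$ be this profile plus $\e S_1$. For $0\le s\le1$ we have
$$S''=\cosh^3s\,\big(l_\delta(s)+O(1)\big),$$
where $l_\delta$ is the mollification of $\log(1/|s|)$. This function is nonincreasing for $s>0$, and $l_\delta(s)\ge\log(1/(s+\delta))$. Therefore, for small $\theta$ and $\delta$, we have $S'/\theta\ge l_\delta-C$ and
$$G[S,\tau]/\theta\ge\big(2\tau'-(1+\tau/\theta)\cosh^3s\big)\,l_\delta-C\ge\tfrac\e2\,l_\delta-C\ge1 .$$
So~\eqref{GOAL} holds for small $\delta$. It still holds if we add to $k_0+\e k_1$ a small radial bump, supported in $B_{1/2}$ and positive at $0$. We let $k$ be the resulting density divided by its mass, and $\varpi$ be $\e\varpi_1$ divided by the same mass. Since $\ell>|p|/2$, only $k_1$ contributes to $\sigma_{k,\varpi}$, and (i) and (iii) follow.
\end{proof}

\medskip\noindent\textbf{The nonlinearity and its layers.}
In $\R^5$ we use the kernel $k(x)\kappa(t)$, with $\kappa$ smooth, admissible and supported in $[-1,1]$. We still call it $k$, and we call its marginals $j_p$.

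Let $\pi$ be the product of the uniform probability on $\{-1,0,1\}$ and a smooth even probability density supported in $[-1,1]$. Its points are written $\mathbf a=(i,\xi)$. Let $c_0:=(2-\varpi)/3$. For small $\eta>0$ we define
$$\Phi(v):=\eta v+(1-\eta)\int\sgn(v-ic_0-\eta\xi)\,d\pi(\mathbf a),\qquad g:=\Phi^{-1},\qquad f(s):=s-g(s).$$
These functions are smooth and odd, with $\eta\le\Phi'\le C$, and~\eqref{EQ} becomes $u=\Phi(k*u)$. We have $g(\pm1)=\pm1$. Also $g'=1/\eta>3$ on two half-lines which contain $1$ and $-1$ in their interiors; we call them the \emph{linear zones}.

Condition~\eqref{W} holds for small $\eta$, with the even function $W(s):=-\int_{-1}^sf$. Indeed, $g(s)>s$ for $-1<s<-c_0-\eta$. Moreover, as $\eta\to0$, $W$ converges uniformly on $[-1,0]$ to a function which equals $(1+s)(\frac{1-s}2-c_0)$ on $[-1,-\frac13]$ and increases on $[-\frac13,0]$. This function is positive on $(-1,0]$ because $c_0<\frac23$.

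\begin{lem}\label{LAYER}
For small $\eta$, and for $p$ in a conical neighbourhood $\mathcal P$ of $(\R^4\setminus\{0\})\times\{0\}$, there is a smooth function $U(s,p)$, odd in $s$, such that
$$g(U)=j_p*U,\qquad U_s>0 .$$
As $s\to\pm\infty$, $U\mp1$ and its derivatives decay exponentially. The $0$-homogeneous field
$$T(p):=\frac12\iint U_s(s,p)\,U(s+p\cdot z,p)\,z\,k(z)\,dz\,ds$$
satisfies $T(p)\cdot p>0$, and $F\dv T(\nabla F)\ge cF^2$ on $\{r=1\}$.
\end{lem}

\begin{proof}
By scaling we may take $|p|=1$. Let
$$\tilde\jmath:=(1-\eta)\sum_{l\ge0}\eta^lj_p^{*(l+1)},\qquad J:=\tilde\jmath*\sgn .$$
These functions are smooth in $(s,p,\eta)$, also at $\eta=0$. We look for an odd continuous function $\mathbf s(\mathbf a)$ such that
\begin{equation}\label{IFT}
\int J\big(\mathbf s(\mathbf a)-\mathbf s(\mathbf a')\big)\,d\pi(\mathbf a')=ic_0+\eta\xi .
\end{equation}
For $\eta=0$ and $p_5=0$, Lemma~\ref{KERNEL}(i) gives $J(\ell)=1-\varpi$ and $J(2\ell)=1$, so $\mathbf s=i\ell(p)$ is a solution. The linearization there is
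$$h\mapsto2\int j_p\big((i-i')\ell\big)\big(h(\mathbf a)-h(\mathbf a')\big)\,d\pi(\mathbf a').$$
This is multiplication by a positive function plus an operator of finite rank. Its kernel consists of the constants, since $j_p(0),j_p(\ell)>0$. So it is invertible on odd functions, and the implicit function theorem solves~\eqref{IFT} smoothly in $(p,\eta)$.

Put $U_0(s):=\int\sgn(s-\mathbf s(\mathbf a))\,d\pi$ and $v:=\tilde\jmath*U_0$. For $\eta>0$ we have $v'>0$, and~\eqref{IFT} says that $v(\mathbf s(\mathbf a))=ic_0+\eta\xi$. So $U:=(1-\eta)U_0+\eta v$ satisfies $U=\Phi(v)$ and $j_p*U=v$. The decay follows from the series for $\tilde\jmath$.

Finally, we have
$$T=\frac14\iiint\sgn(s-s'+p\cdot z)\,z\,k(z)\,dz\,dU(s)\,dU(s').$$
The integral in $z$ is smooth and compactly supported in $s-s'$, so $T$ is smooth in $(p,\eta)$ up to $\eta=0$. At $\eta=0$ and $p_5=0$ we have $dU=\frac23(\delta_{-\ell}+\delta_0+\delta_\ell)$, and hence
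$$T=\frac19\int\big(3+4\cdot\one_{\{|p\cdot z|>\ell\}}\big)\sgn(p\cdot z)\,z\,k(z)\,dz=\frac13\nabla\sigma(p).$$
The construction commutes with the symmetries of $k$, so $\dv T(\nabla F)$ vanishes on $\{F=0\}$ for every $\eta$. Therefore Lemma~\ref{KERNEL}(iii) persists for small $\eta$, and so does $T\cdot p>0$.
\end{proof}

From now on $\eta$ is fixed. The next lemma bends the layers. Expansions with direction-dependent layers and a first corrector go back to~\cite{KS}; we need one more order. For a function $\zeta$, set $H[\zeta]:=\dv T(\nabla\zeta)$. Let also $E(s,p):=U_s/\int U_s^2\,ds>0$.

\begin{lem}\label{CORR}
There is a smooth function of the $3$-jet of $\zeta$, of the form
$$Z[\zeta]=U(\zeta,\nabla\zeta)+V_1+V_2,$$
with the following properties. $V_1$ is linear in $D^2\zeta$, and $V_2$ is the sum of a quadratic form in $D^2\zeta$ and a linear form in $D^3\zeta$. Their coefficients depend on $(\zeta,\nabla\zeta)$ and decay exponentially in $\zeta$, together with their derivatives. $Z$ commutes with $\zeta\mapsto-\zeta$ and with the symmetries of $k$.

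Suppose that, within the range of $k$ from a point, $\nabla\zeta$ stays in a fixed compact subset of $\mathcal P$ and $|D^j\zeta|\le C\varrho^{1-j}$ for $2\le j\le4$, with $\varrho$ large. Then at that point, with $H=H[\zeta]$,
\begin{equation}\label{RES}
N(Z[\zeta])=-\Big(H-\zeta\,\frac{\nabla H\cdot\nabla\zeta}{|\nabla\zeta|^2}\Big)E(\zeta,\nabla\zeta)+O(\varrho^{-3}).
\end{equation}
\end{lem}

\begin{proof}
Let $Lh:=g'(U)h-j_p*h$, acting on continuous functions bounded by a multiple of $e^{-c|s|}$, with $c$ small. Since $g'(U)=1/\eta$ outside a compact set, $L$ is Fredholm of index zero. By the identity~\eqref{GS} for $L$, its kernel is spanned by $U_s$, and so its range is $U_s^\perp$. We always take solutions orthogonal to $U_s$. They depend smoothly on $(s,p)$ and have the same parity in $s$ as the data.

Give weight $1$ to $A=D^2\zeta$ and weight $2$ to $D^3\zeta$. At a point where $\zeta=s$ and $\nabla\zeta=p$, Taylor's formula gives
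$$N(Z[\zeta])=(LV_1-R_1)+(LV_2-R_2)+O(\varrho^{-3}).$$
Here $R_2$ has weight $2$ and is determined by $U$ and $V_1$, while
$$R_1=\int\Big(\tfrac12U_s(s+p\cdot z,p)\,Az\cdot z+U_p(s+p\cdot z,p)\cdot Az\Big)k(z)\,dz .$$
We differentiate the definition of $T$. In the term containing $U_{sp}$, we integrate by parts in $s$ and change $(s,z)$ into $(s+p\cdot z,-z)$. This shows that
$$\int R_1U_s\,ds=\operatorname{tr}(DT(p)A)=H .$$
Since $R_1$ is even in $s$, there is an even $V_1$ with $LV_1=R_1-HE$.

The map $\zeta\mapsto-\zeta(-\,\cdot)$ changes the signs of $s$ and $A$, and it preserves $p$ and $D^3\zeta$. As $k$ and $V_1$ are even and $g$ and $U$ are odd, it follows that $R_2$ is odd in $s$. So we can solve
$$LV_2=R_2+sE\,\frac{\nabla H\cdot p}{|p|^2},$$
because the right side has weight $2$ and is odd, hence orthogonal to $U_s$.
\end{proof}

\medskip\noindent\textbf{Barriers.}
Let $d:=r^{-\alpha}F$. This function is $1$-homogeneous, with nonvanishing gradient. Consider $\zeta=d+y(r,t)$ at a point where $\zeta=0$ and $y/r$ is small. Up to rotations of $x'$ and $x''$, the direction $x/r$ is determined by $y/r$. So $rH[\zeta]$ is a smooth function of
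$$\mathbf j:=(y/r,\ y_r,\ ry_{rr},\ ry_{tt})\qquad\text{and}\qquad\mathbf j':=(y_t,\ ry_{rt})$$
near zero. Replacing $\zeta$ by $-\zeta(x^\star,-t)$ shows that this function is odd in $\mathbf j$. Hence
\begin{equation}\label{JAC}
rH[\zeta]=\mathcal J(\mathbf j)+O\big(|\mathbf j|\,(|\mathbf j|+|\mathbf j'|)\big),\qquad\text{with }\mathcal J\text{ linear}.
\end{equation}
Let $\Pi(\gamma):=\mathcal J(1,-\gamma,\gamma(\gamma+1),0)$, which corresponds to $y=r^{-\gamma}$. Lemma~\ref{LAYER} gives $\Pi(\alpha)<0$, since $\{d+\lambda r^{-\alpha}=0\}=\{F=-\lambda\}$. On a surface $|x''|-|x'|=\text{const}$, the value of $H$ is a fixed positive multiple of $1/|x'|-1/|x''|$, so $\Pi(0)>0$. We can therefore fix $\gamma\in(0,\alpha)$ with
$$\Pi(\gamma)=0,\qquad\Pi<0\ \text{ in }(\gamma,\alpha].$$
Let $\beta:=\frac{1+\alpha}{1+\gamma}\in(1,2)$ and $\beta'\in(1,\beta)$. Note that $\alpha-\beta\gamma=\beta-1>0$. Let $\chi_0:\R\to[0,1]$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $B\ge4$, $\lambda$ large and $\e\ge0$ small, we set
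$$\zeta:=d+y,\qquad y:=\e tr^{-\gamma}+P,\qquad P:=P_1+P_2+P_3,$$
$$P_1:=\lambda r^{-\alpha},\qquad P_2:=\e(|t|+B)r^{-\beta\gamma},\qquad P_3:=\e^{\beta'}|t|^\beta r^{-\alpha}\chi_0(r/|t|).$$
The function $\zeta$ has a kink at $t=0$. Its two smooth \emph{branches} are obtained by replacing $|t|$ with $\pm t$ in $P_2$, for $\pm t\ge-2$.

Below, $c$ and $C$ do not depend on $B,\lambda,\e$. The symbol $o(1)$ refers to $\e\to0$, with $B$ and $\lambda$ fixed, uniformly in $(x,t)$.

\begin{lem}\label{SURF}
Each branch satisfies $\zeta\ge\lambda r^{-\alpha}-C(1+r)$. Where $|\zeta|\le cr$, we have $c\le|\nabla\zeta|\le C$, $\zeta_t=o(1)$ and $|D^j\zeta|\le Cr^{1-j}$ for $2\le j\le4$. On $\{\zeta=0\}$, we have $H[\zeta]\le-r^{-2-\alpha}$.
\end{lem}

\begin{proof}
Let $X:=\e|t|r^{-1-\gamma}$. If $|t|\le r$ then $X\le\e r^{-\gamma}$, and if $|t|\ge r$ then $P_3/r=\e^{\beta'-\beta}X^\beta$. This proves the lower bound. It also shows that, where $|\zeta|\le r$,
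\begin{equation}\label{XS}
r\ge c\sqrt\lambda,\qquad X=o(1),\qquad P\le Cr,\qquad X(X+\e r^{-\gamma})=o(P/r).
\end{equation}
For the last estimate, use $X\e r^{-\gamma}\le\e P_2/r$ and, when $|t|\ge r$, $X^2\le X^\beta=o(P_3/r)$.

Next,
$$\e^{\beta'}|t|^\beta r^{-\alpha}\le\e^{\beta'-1}(|t|/r)^{\beta-1}P_2 .$$
Hence, in $r^{i+j}\partial_r^i\partial_t^jP_3$, all terms with $j\ge1$ or with a derivative of $\chi_0$ are $o(P_2)$. Moreover $P_2=o(r)$. So at scale $r$ the jet of $\zeta$ differs by $o(1)$ from that of
$$d+\lambda'r^{-\alpha}=r^{-\alpha}(F+\lambda'),$$
where $\lambda'$ is the value of $r^\alpha(P_1+P_3)$ at the given point. The bounds on the derivatives follow.

Now let $\zeta=0$, and fix a small $\delta>0$. If $|y|\ge\delta r$, the same comparison and Lemma~\ref{LAYER} give $rH\le-c\delta+o(1)\le-c_\delta P/r$. If $|y|\le\delta r$, then $P/r\le\delta+o(1)$ and
$$\mathcal J(\mathbf j)=\Pi(\alpha)\frac{P_1+P_3}r+\Pi(\beta\gamma)\frac{P_2}r+o\Big(\frac Pr\Big)\le-c\,\frac Pr .$$
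Also $|\mathbf j|\le C(X+P/r)$ and $|\mathbf j'|\le C(\e r^{-\gamma}+P/r)$. By~\eqref{XS}, the error in~\eqref{JAC} is at most $(C\delta+o(1))P/r$. In both cases $H\le-cP/r^2\le-c\lambda r^{-2-\alpha}$.
\end{proof}

We now define
$$\Psi:=\sgn\zeta+\chi_0\Big(\frac{\zeta}{\log^2(2+r)}\Big)\big(Z[\zeta]-\sgn\zeta\big),$$
where we use one branch for $t\ge0$ and the other for $t<0$. By Lemma~\ref{SURF}, the second term vanishes unless $r\ge c\sqrt\lambda$. We also set
$$\delta_0:=(\sqrt\lambda+r)^{-(5+\alpha)/2},\qquad\mu:=\e(1+r)^{-\beta\gamma},$$
$$\ou:=\Psi+\delta_0+\mu e^{-|t|}\big(1-A_0U_s(d,\nabla d)\big),\qquad\uu(x,t):=-\ou(x^\star,-t).$$
(At $x=0$ the term with $U_s$ is omitted.) To choose $A_0$, let $\hat\kappa:=\int e^t\kappa(t)\,dt\in(1,3)$. Since $g'(U)>3$ for large $|s|$, we can fix $A_0$ so large that
\begin{equation}\label{A0}
g'(U)-\hat\kappa+A_0(\hat\kappa-1)\,g'(U)\,U_s\ge c\qquad\text{for all }s\in\R\text{ and }p\in\nabla d(S^3).
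\end{equation}

\begin{lem}\label{BAR}
There is $S_*>0$ such that, if $\lambda$ is large and $\e$ is small in terms of $B$ and $\lambda$, then $N(\ou)>0$ outside
$$\cZ:=\{r\ge\e^{-1/4},\ |t|\le1,\ |d|\le S_*\},$$
and $N(\ou)\ge-C\mu$ in $\cZ$. For $\e=0$, the set $\cZ$ is empty.

Moreover, for every large $S$ there is $c_S>0$ such that, if in addition $B$ and $\lambda$ are large in terms of $S$, then for $t\le t'$
\begin{equation}\label{ORD}
\ou(x,t')-\uu(x,t)\ge c_S\,B\mu\,\one_{\{|\zeta(x,t')|<S\}} .
\end{equation}
\end{lem}

\begin{proof}
Consider a single branch, at a point where $|\zeta|\le3\log^2(2+r)$. We follow the flow of $\nabla\zeta/|\nabla\zeta|^2$ to $\{\zeta=0\}$. It stays in the domain of the branch, since $|\zeta_t|\le C\e r^{-\gamma}$ for $|t|\le r/2$. By Taylor's formula along this flow, the bracket in~\eqref{RES} is a value of $H$ on $\{\zeta=0\}$ plus $O(\zeta^2r^{-3})$. So Lemma~\ref{SURF} gives
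$$N(\Psi)\ge r^{-2-\alpha}E-Cr^{-3}.$$
At all other points $N(\Psi)=0$. We have $g'(\Psi)>3$ for large $|\zeta|$ and $E\ge c$ for bounded $\zeta$. Also $2+\alpha<(5+\alpha)/2<3$, and $k*\delta_0/\delta_0\to1$ uniformly as $\lambda\to\infty$. Therefore, for large $\lambda$,
$$N(\Psi+\delta_0)\ge c\,\delta_0\quad\text{for each branch}.$$
For $|t|\le1$, the functions $\Psi$ of the two branches differ by at most $C\mu e^{-c|\zeta|}$.

If $r\le\e^{-1/4}$ or $|t|\ge\log^2r$, then $\mu e^{-|t|}=o(\delta_0)$, and so $N(\ou)>0$. At the remaining points, $\Psi=U(d,\nabla d)+o(1)$, and $\nabla d$ and $\log\mu$ vary by $o(1)$ over the range of $k$. If $|t|\ge1$ there, the identity $j_p*U_s=g'(U)U_s$ shows that $N(\ou)/(\mu e^{-|t|})$ is at least the left side of~\eqref{A0} minus $o(1)$. If $|t|\le1$, we use $\kappa*e^{-|\cdot|}\le\hat\kappa e^{-|\cdot|}$ to get
$$N(\ou)\ge\mu\Big(\big(g'(U)-\hat\kappa\big)e^{-|t|}-Ce^{-c|d|}-o(1)\Big).$$
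This is at least $-C\mu$, and it is positive for $|d|\ge S_*$ if $S_*$ is large. The first statement is proved.

For~\eqref{ORD}, fix $h=t'-t\ge0$ and put
$$\zeta^+:=\zeta(x,t+h),\qquad\zeta^-:=d+\e tr^{-\gamma}-P,\qquad\Delta:=\ou(x,t+h)-\uu(x,t).$$
The barrier $\uu$ is built from $\zeta^-$ as $\ou$ is from $\zeta$, with the signs of the last two terms reversed. The gap $\Gamma:=\zeta^+-\zeta^-$ satisfies $\Gamma\ge B\mu$ and $\Gamma>0$. We claim that $\Delta\ge c_S\min\{\Gamma,1\}$ wherever $\zeta^-<S$ and $\zeta^+>-S$.

If $\Gamma$ exceeds a large constant depending on $S$, this follows from the limits of $U$ at $\pm\infty$. Otherwise both $\zeta^\pm$ are bounded. By the proof of Lemma~\ref{SURF}, the derivatives of $\Gamma$ of orders $1$ to $3$ are then at most $C(r^{-1}+B^{-1})\Gamma$. Since $Z$ increases in its first variable at a rate at least $c_S$, and since $\mu\le\Gamma/B$, the claim follows from the mean value theorem.

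At all other points, both barriers lie in the same linear zone and satisfy $N(\ou)\ge0\ge N(\uu)$. So $\Delta\ge\eta\,k*\Delta$ there. Hence $\inf\Delta\ge0$, and~\eqref{ORD} follows.
\end{proof}

The function $\ou$ may fail to be a supersolution in $\cZ$. We make up for this by using the odd symmetry of the solution.

\begin{proof}[End of the proof of Theorem~\ref{NEG}]
Fix $L$, depending only on $S_*$, $d$ and $k$, such that each point of $\cZ$, together with the range of $k$ around it, lies in a ball of radius $L$ centred on $\{d=0,\ t=0\}$. Fix $S$ large, with $|d|<S-1$ on such balls. Then take $B$ and $\lambda$ large, and finally $\e>0$ small. By~\eqref{ORD},
$$u_*(x,t):=\sup_{t'\le t}\uu(x,t')\ \le\ u^*(x,t):=\inf_{t'\ge t}\ou(x,t').$$
Consider the continuous invariant functions $v:\R^5\to[-2,2]$ which are nondecreasing in $t$ and satisfy $v(x^\star,-t)=-v(x,t)$. For such $v$, set $u:=\max\{u_*,\min\{v,u^*\}\}$. The map $v\mapsto\Phi(k*u)$ preserves this convex set, is continuous for locally uniform convergence, and has equi-Lipschitz range. By the Schauder--Tychonoff theorem, it has a fixed point $v$.

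We claim that $v\le\ou$. Let $\Delta:=\ou-u\ge0$. Since
\begin{equation}\label{CMP}
g(\ou)-g(v)=N(\ou)+k*\Delta,
\end{equation}
the claim holds outside $\cZ$. Take a point of $\cZ$, and let $\mathbf B$ be the corresponding ball of radius $L$. The values of $\mu$ on $\mathbf B$ are comparable. The map $(x,t)\mapsto(x^\star,-t)$, followed by suitable rotations of $x'$ and $x''$, preserves $\mathbf B$. Hence $\int_{\mathbf B}u=0$, and~\eqref{ORD} gives
\begin{equation}\label{GAP}
\int_{\mathbf B}\Delta=\frac12\int_{\mathbf B}(\ou-\uu)\ge cB\mu .
\end{equation}
At each point of $\mathbf B$, either $u=u_*$ or $u\le v$. Using~\eqref{ORD} in the first case and~\eqref{CMP} in the second, we get
$$\Delta\ge\min\{cB\mu,\ \eta\,k*\Delta-C\mu\}\quad\text{in }\mathbf B .$$
Starting from~\eqref{GAP}, we iterate this a bounded number of times along chains of balls of radius $r_0/4$. We obtain $\Delta\ge(cB-C)\mu$ in $\mathbf B$. For $B$ large, the right side of~\eqref{CMP} is then positive at the given point, and the claim is proved.

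Since $v$ is nondecreasing in $t$, the claim gives $v\le u^*$. By symmetry $v\ge u_*$, and so $u=v=\Phi(k*u)$. Thus $u$ solves~\eqref{EQ}, it is smooth with bounded derivatives, and $\uu\le u\le\ou$. From $\sup|u|\le\Phi(\sup|u|)$ we get $|u|\le1$.

We now prove~\eqref{LIM}. The limit $u^+$ of $u(\cdot,t)$ as $t\to+\infty$ solves the equation in $\R^4$, and $u^+(x)\ge\uu(x,r/2)$. At $t=r/2$ we have $\e tr^{-\gamma}-P\to+\infty$ as $r\to\infty$. So every translate $v$ of $u^+$ satisfies
\begin{equation}\label{FAR}
v(x)\to1\quad\text{as }|x|\to\infty\text{ with }d(x)\ge-S .
\end{equation}
For $\lambda'\ge\lambda$, let $\uu_{\lambda'}$ be the lower barrier with parameters $\lambda'$ and $\e=0$. It is independent of $t$, continuous in $(x,\lambda')$, and a strict subsolution. By~\eqref{FAR}, there is $R$, independent of $\lambda'$, with the following property: if $v<\uu_{\lambda'}$ at a point outside
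$$K_{\lambda'}:=\{r\le R,\ d-\lambda'r^{-\alpha}\ge-S\},$$
then both values lie in the same linear zone. As at the end of the proof of Lemma~\ref{BAR}, the inequality $v\ge\uu_{\lambda'}$ on $K_{\lambda'}$ implies the same inequality in $\R^4$. It is then strict, since $N(\uu_{\lambda'})<0$.

So the set of $\lambda'\ge\lambda$ for which $v\ge\uu_{\lambda'}$ is open and closed. It contains all large $\lambda'$, because $K_{\lambda'}$ is then empty. Hence every translate of $u^+$ lies above $\uu_\lambda$, and $u^+\ge\sup\uu_\lambda\ge1$. With the odd symmetry, this proves~\eqref{LIM}.

The function $u_t\ge0$ is not identically zero and solves $g'(u)u_t=k*u_t$, so $u_t>0$. By invariance, $\nabla u(0,0)$ is parallel to $e_5$. If $u$ were one-dimensional, it would therefore depend only on $t$. But the barriers show that, as $r\to\infty$, $u(x,0)\to1$ along $\{x''=0\}$ and $u(x,0)\to-1$ along $\{x'=0\}$.
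\end{proof}

\section*{Stable solutions}

The same barriers give a counterexample, one dimension lower, under the stability assumption of~\cite{HV}.

\begin{thm}\label{STAB}
Let $n\ge4$. There are a smooth admissible kernel, a smooth $f$ satisfying~\eqref{W}, and a solution $u$ of~\eqref{EQ} with $\|u\|_{C^1(\R^n)}<+\infty$, such that $\mathcal L\psi=f'(u)\psi$ has a positive solution in $\R^n$ but $u$ is not one-dimensional.
\end{thm}

\begin{proof}
It suffices to take $n=4$. For $\e=0$, Lemma~\ref{BAR} gives a strict subsolution $\uu$ and a supersolution $\ou\ge\uu$ in $\R^4$. The iterates $u_0:=\uu$, $u_{i+1}:=\Phi(k*u_i)$ increase strictly. They converge locally uniformly to an invariant solution $u$ with $\uu\le u\le\ou$. This solution is not constant, while an invariant one-dimensional function on $\R^4$ is constant.

The functions $h_i:=u-u_i>0$ satisfy $a_ih_i\ge a_ih_{i+1}=k*h_i$, where $a_i\to g'(u)$ locally uniformly. By~\eqref{GS}, the operator $M:=g'(u)-k*{}$ is nonnegative on $L^2$.

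Let $\psi_j\in L^2$ solve $(M+1/j)\psi_j=\one_{B_1(je_1)}$. Testing with its negative part gives $\psi_j\ge0$, and then $\psi_j>0$. The argument for~\eqref{HAR} shows that the functions $\psi_j/\psi_j(0)$ are bounded above and below on each compact set, for large $j$. They are also equicontinuous there, by the equation. Any limit $\psi$ is positive and solves $M\psi=0$.
\end{proof}

We point out what these results leave undecided. Unlike the planar theorem of~\cite{HV}, Theorem~\ref{POS} assumes~\eqref{LIM} and~\eqref{W}, and we have not been able to remove these assumptions when $n=4$. Nor do our arguments settle the case of stable solutions in $\R^3$ for a general admissible kernel.

\begin{thebibliography}{99}\small

\bibitem{AAC} G. Alberti, L. Ambrosio, X. Cabr\'e, On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property, Acta Appl. Math. 65 (2001).

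\bibitem{AB} G. Alberti, G. Bellettini, A nonlocal anisotropic model for phase transitions. I. The optimal profile problem, Math. Ann. 310 (1998).

\bibitem{AC} L. Ambrosio, X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000).

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{Be} C. Bellettini, Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi, Invent. Math. 240 (2025).

\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, Minimal cones and the Bernstein problem, Invent. Math. 7 (1969).

\bibitem{CEF} X. Cabr\'e, I. U. Erneta, J.-C. Felipe-Navarro, A Weierstrass extremal field theory for the fractional Laplacian, Adv. Calc. Var. 17 (2024).

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.

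\bibitem{CLL} L. Chen, J. Lan, H. Liu, The anisotropic De Giorgi conjecture in $\R^4$, arXiv:2611.13745.

\bibitem{DKW} M. del Pino, M. Kowalczyk, J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, Ann. of Math. 174 (2011).

\bibitem{FS} M. Fazly, Y. Sire, Symmetry properties for solutions of nonlocal equations involving nonlinear operators, arXiv:1807.06189.

\bibitem{GG} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998).

\bibitem{HRSV} F. Hamel, X. Ros-Oton, Y. Sire, E. Valdinoci, A one-dimensional symmetry result for a class of nonlocal semilinear equations in the plane, arXiv:1507.01830.

\bibitem{HV} F. Hamel, E. Valdinoci, A one-dimensional symmetry result for solutions of an integral equation of convolution type, arXiv:1506.00109.

\bibitem{KS} M. A. Katsoulakis, P. E. Souganidis, Stochastic Ising models and anisotropic front propagation, J. Stat. Phys. 87 (1997).

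\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$, arXiv:2609.21680.

\bibitem{LWWW} H. Lu, S. Wang, J. Wei, Y. Wu, Entire monotone solutions of the anisotropic Allen--Cahn equation in dimension 5, arXiv:2608.30904.

\bibitem{MY} C. Mooney, Y. Yang, The anisotropic Bernstein problem, Invent. Math. 235 (2024).

\bibitem{Mo} F. Morgan, The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing, Math. Ann. 289 (1991).

\bibitem{O} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint (2026), github.com/openai/math.

\bibitem{S} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009).

\bibitem{Si} L. Simon, On some extensions of Bernstein's theorem, Math. Z. 154 (1977).

\bibitem{SZ} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, Arch. Ration. Mech. Anal. 141 (1998).

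\end{thebibliography}

\end{document}
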